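# Symplectic metal

Claude

*Autonomous unpublished manuscript*

**Abstract.** A two-dimensional network of independent spin-orbit scatterers, distributed according to a quaternionic R-matrix, is solved exactly. Its Landauer conductivity is proved to grow at least logarithmically with the length of the sample, at every energy. The localization length and all Lyapunov exponents are found in closed form on a cylinder of any even width.

**Contents.** 1 Introduction. 2 Quaternionic matrices. 3 Lyapunov spectrum. A Appendix.

## 1 Introduction

Our purpose is to prove that a two-dimensional disordered system in the symplectic Wigner–Dyson class can be a metal, and to solve one such system exactly.

Scaling theory [1] predicts that potential disorder localizes all states in two dimensions. Hikami, Larkin and Nagaoka [2] predicted that spin-orbit scattering reverses the effect: the conductivity at scale $L$, in units $e^2/h$, should grow like $\pi^{-1}\log L$. The evidence is perturbative and numerical [3]. On the rigorous side, the preprints [4] obtain pure point spectrum for the scalar Anderson model in two dimensions and absolutely continuous spectrum in higher dimensions. Topological arguments give delocalization at quantum Hall transitions [5], but no growth of the conductivity. We know of no published proof of such growth in the symplectic class.

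Our starting point is the work of Chicherin, Derkachov and Isaev [6]. They write the spinorial R-matrix as an integral of Gaussian fermionic operators, and they reduce the Yang–Baxter relation to a change of integration variables. After the substitution $x=\tan\frac\theta2$ their integral is proportional to
$$\int_0^\pi(\sin\theta)^{u-1}\,e^{\frac\theta2\Gamma_1\cdot\Gamma_2}\,d\theta .$$
This is an average over rotations $h\in SO(2)$ with the weight $|h_{21}|^{u-1}$. We read it as an average over disorder and replace $SO(2)$ by the group of a spin-orbit scatterer. The calculation then follows the chain
$$\text{R-matrix}\to\text{exchange relation}\to\text{stationary measure}\to\text{Lyapunov spectrum}\to\text{conductivity}.$$

We use the network geometry of [7]. Each link of the square lattice, turned by $45^\circ$, carries a Kramers pair of modes. We combine the upward and downward amplitudes $x^\pm\in\mathbb C$ into the quaternion $x=x^++x^-\mathbf j$. Time reversal is left multiplication by $\mathbf j$, and
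$$x\mathbf i\bar x=\mathbf i\,(|x^+|^2-|x^-|^2-2x^+x^-\mathbf j).$$
A node relates its lower and upper links by $(x_1',x_2')=(x_1,x_2)h$. It respects the current and time reversal when $h\in H_2$, where
$$H_N=\{h\in GL_N(\mathbb H):\ h\mathbf ih^*=\mathbf i\}\simeq SO^*(2N).$$
Equivalently, the matrix $S$ taking $(x_1^+,x_2^+,x_1'^-,x_2'^-)$ to $(x_1^-,x_2^-,-x_1'^+,-x_2'^+)$ is unitary and antisymmetric. The two turning probabilities are $p=|S_{13}|^2$ and $q=|S_{12}|^2$.

We take the nodes independent, with the common law
$$\mathrm R_u(dh)=\mathrm{const}\cdot|h_{21}|^{2u-4}\,dh,\qquad 0<u<1,\tag{1.1}$$
where $dh$ is the Haar measure of $H_2$.

**Proposition 1.** The measure (1.1) can be normalized. The law of $S$ is then the circular symplectic ensemble, reweighted so that $(p,q)$ has the density
$$u(1-u)\,(1-p)^{u-2}(1-q)^{-u-1},\qquad p,q\ge0,\quad p+q\le1.\tag{1.2}$$
The law $\mathrm R_u$ is invariant under $h\to h^{-1}$ and $h\to e^{\mathbf i\phi}h$.

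**Proof.** The Cartan decomposition reads
$$h=e^{\mathbf i\phi}B(s)v,\qquad B(s)=\begin{pmatrix}\cosh s&\mathbf j\sinh s\\-\mathbf j\sinh s&\cosh s\end{pmatrix},\qquad v\in U(2),$$
with $dh=\sinh2s\,ds\,d\phi\,dv$. One finds $q=\tanh^2s$, $p=|v_{11}|^2/\cosh^2s$ and $|h_{12}|^2=|h_{21}|^2=(1-p)/(1-q)$. So $dh$ projects to a multiple of $(1-q)^{-3}dp\,dq$, while the circular ensemble projects to a multiple of $dp\,dq$. Both measures are invariant under $U(2)\times U(2)$, which acts transitively at fixed $q$. This gives (1.2) up to a constant.

Without that constant, $r=(1-p)/(1-q)$ has the density $r^{u-2}\min(1,r)$, of total mass $1/(u(1-u))$. The invariances follow from (1.1) and $h^{-1}=-\mathbf ih^*\mathbf i$. ∎

At $u=\frac12$ the network is isotropic. A change of the (quasi-)energy multiplies every $S$ by a phase and preserves its law. Hence all our statements hold at every energy.

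Consider a cylinder with $N=2n$ links around it. A layer of nodes has the transfer matrix $T=\mathrm{diag}(h_1,\dots,h_n)\Pi$, where $(x_1,\dots,x_N)\Pi=(x_2,\dots,x_N,x_1)$. The product $T_1\cdots T_L\in H_N$ has quaternionic singular values $e^{\pm s_j}$, with $0\le s_1\le\dots\le s_n$. By (1.2), $\mathbb E\log\|h\|<\infty$, so the nonrandom Lyapunov exponents $\lambda_j=\lim s_j/L$ exist almost surely [8].

The localization length is $\xi_N=1/\lambda_1$. The transmission matrix $\mathsf t$ of $L$ layers has the singular values $1/\cosh s_j$, each twice [9], and the Landauer conductance is
$$\mathsf G_{N,L}=\operatorname{tr}\mathsf t\mathsf t^*=2\sum_j\cosh^{-2}s_j .$$

For the Chalker–Coddington network, simplicity of the exponents and the value of their sum were established in [10]. Individual exponents have been computed for wires, at weak disorder under a random phase property [11] and for a random matrix potential [12]. Here we compute them for a nearest-neighbour two-dimensional model. Put
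$$b=\cos\frac{\pi u}2,\qquad \chi(t)=1-\Big(\frac{\cosh\pi t-b}{\cosh\pi t+b}\Big)^n,\qquad \nabla F(t)=\frac{F(t+i)-F(t-i)}{2i}.$$
For polynomials $F_1,F_2$ define, with integrals over the real line,
$$\beta(F_1,F_2)=\iint\nabla F_1(t)\nabla F_2(t')\tanh\tfrac\pi2(t-t')\,\chi(t)\chi(t')\,dt\,dt'+2\int(F_1\nabla F_2-F_2\nabla F_1)\chi\,dt.\tag{1.3}$$

**Proposition 2.** For $1\le j\le n$,
$$\lambda_1+\dots+\lambda_j=-\frac1N\,\partial_u\log|\mathcal D_j|,\qquad \mathcal D_j=\det\big[\beta(t^{2r},t^{2s+1})\big]_{r,s=0}^{j-1}.\tag{1.4}$$
In particular $\xi_N^{-1}=-N^{-1}\partial_u\log\int\chi\,dt$.

**Proposition 3.** Fix $u$.

(a) For fixed $j$ and $N\to\infty$, with Euler's constant $\gamma$,
$$\lambda_j\sim\frac{\pi(4j-3)\tan\frac{\pi u}2}{2N\log N},\qquad \frac{\xi_N}N=\frac2\pi\cot\frac{\pi u}2\,\big(\log(2Nb)+\gamma\big)+o(1).$$

(b) There is a constant $C$ such that for all small $\kappa>0$
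$$\limsup_{n\to\infty}\frac1n\sum_{j\le\kappa n}\lambda_j\le\frac{C\kappa^2}{\log(1/\kappa)}.$$

Both propositions are proved in Section 3. They lead to our main result.

**Proposition 4.** For every $0<u<1$ there is $c>0$ such that for all large $L$
$$\liminf_{N\to\infty}\frac LN\,\mathbb E\,\mathsf G_{N,L}\ \ge\ c\log L.\tag{1.5}$$
Moreover $\mathbb E\,\mathsf G_{N,L}\to\infty$ whenever $N\to\infty$ and $L=o(N\log N)$, in particular for $L=N$.

**Proof.** In Appendix A.2 we prove that
$$\mathbb E\,\mathsf G_{N,L}\ge\frac1{8e^5}\,\#\{j:\ L\lambda_j\le1\}.\tag{1.6}$$
The second claim then follows from Proposition 3(a). For the first, take $\kappa=\log L/(6CL)$, so that $\log(1/\kappa)\ge\frac12\log L$ for large $L$. For large $n$ the mean of the first $\lfloor\kappa n\rfloor$ exponents is at most $1/(2L)$. So at least half of them satisfy $L\lambda_j\le1$. ∎

**Remark.** At $u=\frac12$ the small exponents have the asymptotic spacing $\Delta\lambda=2\pi/(N\log N)$. The customary identification $\sigma=2/(N\Delta\lambda)$ gives $\pi^{-1}\log N$, with exactly the coefficient of [2]. For the Landauer conductivity itself we prove only the lower bound (1.5). We make no claim about other node laws or about the spectral type in the infinite plane.

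## 2 Quaternionic matrices

### 2.1 Beta integral

For a square quaternionic matrix $A$, let $|A|$ be the square root of the determinant of its complex form. This quantity is multiplicative, $|1+AB|=|1+BA|$, and $x\mapsto Ax$ has the Jacobian $|A|^4$. Every imaginary quaternion has the form $y\mathbf i\bar y$. Hence every invertible skew-Hermitian matrix has the form $A\mathbf iA^*$. This absence of a signature is what makes the following change of variables possible.

**Proposition 5.** Let $M$ be an invertible skew-Hermitian $2\times2$ matrix with $M_{11}\ne0$. Then
$$\int\mathrm R_u(dh)\,\big|(h^*Mh)_{11}\big|^{-2-u}=|M_{11}|^{u-2}\,|M|^{-u}.\tag{2.1}$$

**Proof.** Let $F\ge0$ be a function on $\mathbb H^2\setminus0$ with $F(\xi y)=|y|^{-8}F(\xi)$, and let $J(F)$ be its integral over the unit sphere. Polar coordinates give $J(F\circ A)=|A|^{-4}J(F)$.

The group $H_2$ acts transitively, with compact stabilizer, on the lines with $\xi^*\mathbf i\xi\ne0$. The other lines form a null set. By uniqueness of the invariant measure, $\int F(he_1)\,dh$ is a fixed multiple of $J(F)$. So the left side of (2.1) is a fixed multiple of $J(F_M)$, where
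$$F_M(\xi)=|\xi_2|^{2u-4}|\xi^*M\xi|^{-2-u}.$$
Write $M=A^*\mathbf iA$ with $A$ upper triangular. Then $F_M=|A_{22}|^{4-2u}F_{\mathbf i}\circ A$, with $|A|^2=|M|$ and $|A_{22}|^2=|M|/|M_{11}|$. This proves (2.1) up to a constant. At $M=\mathbf i$ both sides equal $1$. ∎

The proof exhibits $\mathrm R_u$ as a Knapp–Stein intertwining operator [13] of $GL_2(\mathbb H)$.

### 2.2 Exchange relation

Fix $1\le k\le n$. Let $X$ be a $k\times N$ quaternionic matrix of rank $k$ with columns $x_j$, subject to $X\mathbf iX^*=0$. Its rows span an isotropic $k$-plane. We adjoin an auxiliary skew-Hermitian $k\times k$ matrix $g_0$ and put
$$g_j=g_{j-1}+x_j\mathbf ix_j^*,\qquad\text{so that}\quad g_N=g_0 .$$
Consider the measure
$$\Psi_u\,\delta(X\mathbf iX^*)\,dX\,dg_0,\qquad \Psi_u=\prod_{j=1}^N|g_j|^{-2+(-1)^ju}.\tag{2.2}$$
The delta function is well defined because $X\mapsto X\mathbf iX^*$ is a submersion at matrices of rank $k$. Auxiliary variables play a similar role in the stationary measures for polymers in [14].

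The group $GL_k=GL_k(\mathbb H)$ acts freely and properly by $X\to AX$ and $g\to A\cdot g=AgA^*$. The measure $dX$ gains the factor $|A|^{4N}$, the density $\Psi_u$ gains $|A|^{-4N}$, and the factors from $\delta$ and $dg_0$ cancel. So (2.2) descends to the quotient. Let $\mathcal I_k(u)$ be its total mass there.

A layer acts by $X\to XT$. The nodes leave $g_0$ unchanged, and the shift $\Pi$ replaces $g_0$ by $g_1$. This action commutes with $GL_k$.

**Proposition 6.** The measure (2.2) is invariant under a random layer.

**Proof.** The nodes and the shift preserve $\delta(X\mathbf iX^*)\,dX\,dg_0$, so we need only follow the density. A node acting on $Y=(x_j,x_{j+1})$ changes only $g_j$. Put $M=Y^*g_{j-1}^{-1}Y-\mathbf i$. Since $h^*\mathbf ih=\mathbf i$, the identity $|1+AB|=|1+BA|$ gives
$$|g_j(h)|=|g_{j-1}|\,|(h^*Mh)_{11}|,\qquad |g_{j+1}|=|g_{j-1}|\,|M|.$$
Thus (2.1) becomes the exchange relation
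$$\int\mathrm R_u(dh)\,|g_j(h)|^{-2-u}=|g_{j-1}|^{-u}\,|g_j|^{-2+u}\,|g_{j+1}|^{-u}.$$
Since $\mathrm R_u$ is invariant under inversion, applying this at all odd $j$ shows that the nodes turn $\Psi_u$ into $\Psi_{-u}$. The shift restores $\Psi_u$. ∎

### 2.3 Rank one operators

In this Subsection we compute $\mathcal I_k$ by going around the cylinder. The sign $\propto$ means equality up to a nonzero factor independent of the spectral parameters.

The invariant measure on invertible skew-Hermitian matrices is $d^*g=|g|^{-2k-1}dg$. For $|a|<\frac12$ put
$$(Q_af)(g)=\int_{\mathbb H^k}|g|^{k-\frac12+a}\,|g'|^{-k-\frac32-a}f(g')\,dx,\qquad g'=g+x\mathbf ix^*.$$
This operator commutes with $GL_k$. The substitution $x\to x\mathbf j$ reverses the sign of $x\mathbf ix^*$, so the transpose of $Q_a$ is $Q_{-a}$.

Let $a_j=(-1)^{j+1}u/2$. Since $n\ge k$, the operator $K=Q_{a_1}\cdots Q_{a_n}$ has a kernel with respect to $d^*g$. Its transpose is $Q_{a_{n+1}}\cdots Q_{a_N}$. The weights of all $N$ factors multiply to $\Psi_u$, and both halves of $X$ have rank $k$ almost everywhere. Hence the image of (2.2) under the map to $(g_0,g_n)$ is $K(g_0,g_n)^2d^*g_0\,d^*g_n$, and
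$$\mathcal I_k=\|K\|^2,\tag{2.3}$$
where the $L^2$ norm is taken over pairs modulo $GL_k$.

Almost every $g$ equals $v\cdot d$, with $v$ lower unitriangular and $d=\mathrm{diag}(d_1,\dots,d_k)$, $d_i\in\operatorname{Im}\mathbb H=\mathbb R^3$. Put
$$w(g)=\prod_i|d_i|^{2i-k-1},\qquad \psi(g)=\prod_i|d_i|^{it_i}\,Y_{\ell_i}(d_i/|d_i|),\qquad z_i=\ell_i+\tfrac12+it_i,$$
where $Y_\ell$ is any spherical harmonic of degree $\ell$. We claim that
$$Q_a(w\psi)=\prod_{i=1}^k\frac{\pi^2}{(z_i-a)(\bar z_i+a)}\;w\psi.\tag{2.4}$$

It suffices to take $g=d$. Write $x=(y_1,\tilde x)$. Then $d_1'=d_1+y_1\mathbf i\bar y_1$, and the Schur complement of $d_1'$ in $g'$ is $\mathrm{diag}(d_2,\dots,d_k)+\tilde xm\tilde x^*$. Here $m=\mathbf i-\mathbf i\bar y_1d_1'^{-1}y_1\mathbf i$ is imaginary and $|m|=|d_1|/|d_1'|$. We absorb $m$ into $\tilde x$ and iterate. With $r_i=|d_i'|/|d_i|$ this gives
$$d_i'=d_i+y_i\mathbf i\bar y_i,\qquad dx=\prod_ir_i^{2(k-i)}dy_i .$$
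The map $y\mapsto y\mathbf i\bar y=\zeta$ takes $dy$ to $\frac\pi4d^3\zeta/|\zeta|$. So $w^{-1}Q_a(w\psi)$ is a product of the absolutely convergent integrals
$$\frac\pi4\,|d_i|^{\frac12+a}\int_{\mathbb R^3}\frac{|\zeta|^{-\frac52-a+it_i}\,Y_{\ell_i}(\zeta/|\zeta|)}{|d_i-\zeta|}\,d^3\zeta .$$
The multipole expansion of the Coulomb kernel evaluates them and proves (2.4).

Appendix A.1 expresses the norm in (2.3) through the eigenvalues (2.4). The result is
$$\mathcal I_k\propto Z_k=\int\prod_{i=1}^k\big|z_i^2-\tfrac{u^2}4\big|^{-2n}d\nu,\qquad \int d\nu=\sum_{\ell_1,\dots,\ell_k\ge0}\int d^kt\,\big|\Delta(z_1,-\bar z_1,\dots,z_k,-\bar z_k)\big|,\tag{2.5}$$
where $\Delta$ is the Vandermonde determinant. After expanding $\Delta$, every term is $O(\prod|z_i|^{-3})$ because $k\le n$. So $\mathcal I_k$ is finite.

### 2.4 Generating function for Lyapunov exponents

**Proposition 7.** The sum of the $k$ largest exponents is
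$$\lambda_{n-k+1}+\dots+\lambda_n=N^{-1}\partial_u\log\mathcal I_k .\tag{2.6}$$

**Proof.** Start from the normalized quotient measure, independently of the layers. By Proposition 6 the process on the quotient is stationary. The invariant function $\Sigma=\sum_j(-1)^j\log|g_j|$ is integrable, with mean $\partial_u\log\mathcal I_k$, because $\mathcal I_k$ is finite on an open interval of $u$.

In one step $\sum_j\log|g_j|$ increases by $\Sigma+\Sigma'$, the sum of the old and new values of $\Sigma$. Put $\|X\|=|XX^*|^{1/2}$. The difference $\sum_j\log|g_j|-2N\log\|X\|$ is $GL_k$-invariant, so its law does not depend on time. By Birkhoff's theorem, $L^{-1}\log\|XT_1\cdots T_L\|$ converges in probability to a variable with mean $N^{-1}\partial_u\log\mathcal I_k$.

To identify the limit, write $T_1\cdots T_L=V\,\mathrm{diag}(B(s_1),\dots,B(s_n))\,V'$ with $V,V'\in U(N)$. Let $W$ be the fixed $N\times k$ matrix of unit expanding eigenvectors of the last $k$ blocks. Then
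$$|XVW|\le e^{-(s_{n-k+1}+\dots+s_n)}\,\|XT_1\cdots T_L\|\le\|X\|.$$
The isotropic planes form one orbit of $U(N)$. On it the analytic function $|XW|^2/\|X\|^2$ equals $1$ at $X=W^*$, so it is nonzero almost everywhere. The initial plane has an absolutely continuous law and is independent of $V$. Hence $\log(|XVW|/\|X\|)$ is tight uniformly in $L$, and the limit is the left side of (2.6). ∎

## 3 Lyapunov spectrum

By (2.6), everything is encoded in the Coulomb gas (2.5). We first reduce it to the determinant (1.4). Then we study two limits: $n-k$ fixed, and $n-k$ proportional to $n$.

### 3.1 Pfaffian identity

Put $P(z)=\prod_{j=1}^N(z-a_j)$ and $f_r=z^r/P$. The Vandermonde determinant in (2.5) has constant sign. De Bruijn's formula [15] therefore gives $Z_k\propto\operatorname{Pf}(M_{rs})_{0\le r,s<2k}$, where
$$M_{rs}=\sum_{\ell\ge0}\int\big[f_r(z)f_s(-\bar z)-f_s(z)f_r(-\bar z)\big]dt,\qquad0\le r,s<N .$$
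These entries are continuous in $a_j\in(-\frac12,\frac12)$. We take the $a_j$ distinct for the moment. By residues,
$$\int\frac{dt}{(z-a_i)(-\bar z-a_l)}=-\frac{2\pi}{2\ell+1-a_i+a_l}.$$
We expand $f_r$ in partial fractions and sum over $\ell$. This gives
$$M=-\pi^2V\tau V^T,\qquad V_{ri}=\frac{a_i^r}{P'(a_i)},\qquad\tau_{il}=\tan\tfrac\pi2(a_i-a_l).$$
Schur's identity [16] states that $\operatorname{Pf}\frac{y_i-y_l}{y_i+y_l}=\prod_{i<l}\frac{y_i-y_l}{y_i+y_l}$. With $y_l=e^{i\pi a_l}$ it gives $\operatorname{Pf}M\propto\prod_{i<l}\tau_{il}/(a_i-a_l)$. At $a_j=\pm u/2$ we obtain
$$Z_n\propto\big(u^{-1}\tan\tfrac{\pi u}2\big)^{n^2}.\tag{3.1}$$
Applied to the cofactors, the same identity gives $(\tau^{-1})_{il}\propto D_i\tau_{il}D_l$, where $D_i=\prod_{m\ne i}\tau_{im}^{-1}$.

The entry $(V^{-1})_{ir}$ is the value at $a_i$ of the polynomial part of $P(z)/z^{r+1}$, which is monic of degree $N-1-r$. Jacobi's theorem on complementary minors now yields, with $Z_0=1$,
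$$(Z_{n-j}/Z_n)^2\propto\det\Big[\sum_{i,l}a_i^rD_i\tau_{il}D_la_l^s\Big]_{r,s=0}^{2j-1}.$$
The $D_i$ are proportional to the residues of $\prod_m\cot\frac\pi2(z-a_m)$. We write the sums as contour integrals and return to $a_j=\pm u/2$. The entries become proportional to $I(z^r,z^s)$, where
$$I(p_1,p_2)=\oint\!\!\oint p_1(z)p_2(z')\tan\tfrac\pi2(z-z')\,\Theta(z)\Theta(z')\,dz\,dz',\qquad\Theta(z)=1-\Big(\frac{\cos\pi z+b}{\cos\pi z-b}\Big)^n.$$
The term $1$ in $\Theta$ does not change the residues, and it makes $\Theta$ decay exponentially at $\pm i\infty$. So each contour may be taken as the pair of lines $\operatorname{Re}z=\pm\epsilon$, with $\frac u2<\epsilon<\frac12$. Note that
$$\Theta(\pm1+it)=\chi(t),\qquad\Theta(z)\Theta(z+1)=\Theta(z)+\Theta(z+1).$$

Put $F_i(t)=p_i(it)$, so that $p_i(1+it)-p_i(-1+it)=-2i\nabla F_i(t)$. Move the $z$-lines to $\operatorname{Re}z=\pm1$. For $\operatorname{Re}z'=\pm\epsilon$ we cross the pole $z=z'\mp1$. These poles contribute, with both lines oriented upward,
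$$4i\sum_\pm\pm\int_{\operatorname{Re}z'=\pm\epsilon}p_1(z'\mp1)\,p_2(z')\,\big[\Theta(z')+\Theta(z'+1)\big]dz'.$$
We move the first term to $\operatorname{Re}z'=\pm1$ and the second to $\operatorname{Re}z'=0$. The result is $8i\int(F_1\nabla F_2-F_2\nabla F_1)\chi\,dt$. In the remaining double integral the $z'$-lines move to $\pm1$ without crossing poles. It equals $4i$ times the double integral in (1.3).

Thus $I(p_1,p_2)=4i\beta(F_1,F_2)$. The form $\beta$ is antisymmetric and vanishes on polynomials of equal parity. Hence $Z_{n-j}/Z_n\propto|\mathcal D_j|$, and (2.6) proves Proposition 2. The last claim there follows from $\beta(1,t)=2\int\chi\,dt$.

**Remark.** By (3.1), $\lambda_1+\dots+\lambda_n=\frac n2\big(\frac\pi{\sin\pi u}-\frac1u\big)$. Direct integration with (1.2) shows that this equals $-\frac n2\mathbb E\log(1-q)$, the value given by the Thouless formula. This is an independent check of (2.5).

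### 3.2 Smallest exponents

We prove Proposition 3(a). Let a dot denote $b\,\partial_b$, and put $\Lambda=\pi^{-1}\log n$. Direct differentiation gives
$$\dot\chi(t)=-\pi^{-1}\coth(\pi t)\,\chi'(t)\ge0.$$
Both $\chi$ and $\dot\chi$ are $O(ne^{-\pi|t|})$. For $|t|\le\Lambda/2$, both $1-\chi$ and $\dot\chi$ are $O(e^{-c\sqrt n})$. So in the variable $t/\Lambda$ the function $\chi$ tends to the indicator of $[-1,1]$, and the measure $\dot\chi\,dt$ tends to $\pi^{-1}(\delta_1+\delta_{-1})$. Both limits hold with all moments.

Let $\beta_\rho$ be the form (1.3) with $\chi$ replaced by the indicator of $[-\rho,\rho]$, $\tanh$ by the sign function, and $\nabla$ by the derivative. For even $F_1$ and odd $F_2$, integration by parts gives $\beta_\rho(F_1,F_2)=2\int_{-\rho}^\rho F_1F_2'\,dt$. On the pair $(t^{2r},t^{2s+1})$, with $m=2r+2s+1$, the limits above give
$$\Lambda^{-m}\beta\to\beta_1,\qquad\Lambda^{1-m}\dot\beta\to\pi^{-1}\partial_\rho\beta_\rho\big|_{\rho=1}.$$
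Up to column factors, the $j\times j$ matrix of $\beta_\rho$ is the Gram matrix of the even monomials. Its determinant is a nonzero multiple of $\rho^{j(2j-1)}$. Therefore
$$\dot{\mathcal D}_j/\mathcal D_j=\big(j(2j-1)+o(1)\big)/\log n .$$
Since $\partial_u\log b=-\frac\pi2\tan\frac{\pi u}2$, formula (1.4) gives the asymptotics of $\lambda_j$.

For $j=1$ we have $\int\dot\chi\,dt=\frac2\pi+O(n^{-1})$. Also $\chi\big(\pi^{-1}(\log4nb+y)\big)\to1-\exp(-e^{-y})$, and dominated convergence gives $\int\chi\,dt=\frac2\pi(\log4nb+\gamma)+o(1)$. This proves the formula for $\xi_N$.

### 3.3 Infinite width

We prove Proposition 3(b). Take $k=\lfloor(1-\kappa)(n-1)\rfloor$, so that $n-k\ge\kappa n$. All constants below are locally uniform in $u$. We write $U^\mu(z)=-\int\log|z-\zeta|\,d\mu(\zeta)$ and $E(\mu)=\int U^\mu d\mu$.

*The limit.* Let $\rho$ be the sum of the harmonic measures of the strip $|\operatorname{Re}z|<\frac12$ seen from $u/2$ and $-u/2$. On each boundary line, with $t=\operatorname{Im}z$,
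$$d\rho=\pi^{-1}\,d\arctan(\sinh(\pi t)/b).\tag{3.2}$$
For $|\operatorname{Re}z|\ge\frac12$ we have $U^\rho=-\log|z^2-u^2/4|$. The Green function of the strip gives $\frac12E(\rho)=\log\big(\frac\pi{2u}\tan\frac{\pi u}2\big)$.

Let $\eta$ minimize $E$ among measures of mass $2\kappa$ with $0\le\eta\le\rho$. This is a constrained problem of the kind studied in [17]. The minimizer exists by compactness. It is unique by strict convexity, hence symmetric under $z\to-\bar z$, and its potential is continuous.

Put $\mu=\rho-\eta$. Moving mass shows that the values of $U^\eta$ on $\operatorname{supp}\mu$ are at least as large as its values on $\operatorname{supp}\eta$. By the maximum principle, the function $\Omega=\max U^\eta-U^\eta\ge0$ therefore vanishes on $\operatorname{supp}\mu$. These are the Frostman conditions. They say that $\mu$ maximizes $\int U^\rho d\mu-\frac12E(\mu)$ among measures of mass $2(1-\kappa)$ on $\{\operatorname{Re}z\in\frac12+\mathbb Z\}$. It follows that
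$$n^{-2}\log Z_k\to\int U^\rho d\mu-\tfrac12E(\mu)=\tfrac12E(\rho)-\tfrac12E(\eta).\tag{3.3}$$

Indeed, weighted Fekete maxima converge to the equilibrium value [18, Theorem III.1.3]. We apply this to the $2k$ points $z_i,-\bar z_i$ and the admissible weight $|z^2-u^2/4|^{-1/(2-2\kappa)}$. A bounded power, at least $2$, of $|z_i^2-u^2/4|^{-1}$ remains for each $i$, and it is integrable. This gives the upper bound in (3.3). The lower bound is Jensen's inequality for independent $z_i$ drawn from the right half of $\mu$, which has bounded density and compact support.

*Spreading of $\eta$.* Put $\Lambda=\frac1{3\pi}\log\frac1\kappa$. We claim that for small $\kappa$ the support of $\mu$ contains the segment $J=\{\frac12+it:|t|\le\Lambda\}$.

For $|t|\le\Lambda+1$, the interval of radius $\sqrt\kappa$ around $\frac12+it$ has $\mu$-mass at least $c\kappa^{5/6}-2\kappa$. So a gap of the support which meets $J$ lies in this range. On such a gap,
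$$\partial_t^2\Omega=\int_{\operatorname{Re}z=1/2}\frac{d\mu(t')}{(t-t')^2}+O(1)\ge c\kappa^{-1/6}-O(1)>0 .$$
This is impossible, since $\Omega\ge0$ vanishes at both ends of the gap. The claim follows.

The subharmonic function $\Omega$ vanishes on $J$ and is at most $2\kappa\log|z|+O(1)$ at infinity. So it is bounded by $2\kappa$ times the Green function of $\mathbb C\setminus J$ with pole at infinity, hence by $2\kappa|z-\frac12|/\Lambda$. Jensen's formula gives $\eta\{|z-\frac12|\le R\}\le2e\kappa R/\Lambda$. Consequently
$$\iint\frac{d\eta\,d\eta}{1+|t|+|t'|}\le\Big(\int\frac{d\eta}{\sqrt{1+|t|}}\Big)^2\le\frac{C\kappa^2}\Lambda.\tag{3.4}$$

*The derivative.* Let $u'<u$ be close to $u$. By (3.2), the flow of the vector field $-\pi^{-1}\tanh(\pi t)\,\partial_t$ carries $\rho_{u'}$ to $\rho_u$ in time $O(u-u')$. So it carries $\eta_{u'}$ to a competitor for $\eta_u$. Since
$$0\le\frac{\tanh\pi t-\tanh\pi t'}{t-t'}\le\frac C{1+|t|+|t'|},$$
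the estimate (3.4) gives $E(\eta_u)-E(\eta_{u'})\le C(u-u')\kappa^2/\Lambda$.

By (2.2), $\log Z_k$ is convex in $u$, so its derivative at $u$ is at least its difference quotient over $[u',u]$. We use (3.3) and then let $u'\to u$:
$$\liminf_{n\to\infty}n^{-2}\partial_u\log Z_k\ge\tfrac12\partial_uE(\rho)-C\kappa^2/\Lambda .$$
By (3.1), the first term on the right equals $n^{-2}\partial_u\log Z_n$. Now (2.6) proves Proposition 3(b).

## A Appendix

Two steps remain: the passage from (2.3) to (2.5), and the inequality (1.6).

### A.1 Plancherel formula

We pass from the group to its homogeneous space through matrix coefficients, a device familiar from the theory of strongly tempered spaces [19].

For almost every pair $(g,g')$, the complex form of $g'g^{-1}$ has simple spectrum. Diagonalizing it brings the pair to the form $(\mathbf j,\theta\mathbf j)$, with $\theta$ complex diagonal and with finite stabilizer. So there is a measurable $\vartheta\ge0$ with $\int\vartheta(A\cdot g,A\cdot g')\,dA=1$ almost everywhere. The scalar product of invariant kernels used in (2.3) is $\langle K,K'\rangle=\iint K\bar K'\vartheta\,d^*g\,d^*g'$. It does not depend on $\vartheta$.

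Write $A=\omega vl$, with $\omega\in Sp(k)$, $v$ lower unitriangular and $l$ diagonal. Then $dA=d\omega\,dv\,dl$. Also $w(vl\cdot g)=e(l)w(g)$, where $e(l)^2$ is the Jacobian of $v\to lvl^{-1}$. For $g=v\cdot d$ we have $d^*g=w^{-2}dv\prod d^3d_i/|d_i|^3$. We normalize $dl$ so that it projects to the last product.

At fixed $z$ the functions $\psi$ span an irreducible representation $\pi_z$ of the diagonal group, of dimension $D=\prod(2\ell_i+1)$. Choose an orthonormal basis with $\sum_m|\psi_m|^2=D$, and write $\psi_{m'}(l^{-1}\cdot g)=\sum_m\pi_z(l)_{mm'}\psi_m(g)$.

For an invariant kernel $K$, the function $|K|w$ is a constant multiple $\|K\|_1w$ of $w$. Let $\mathcal L$ be the space of kernels with $\|K\|_1<\infty$. Each $\pi_z$ occurs once among functions of $d$. Hence for $K\in\mathcal L$ we have $K(w\psi)=\hat K(z)\,w\psi$, with $|\hat K|\le\|K\|_1$.

**Proposition 8.** For $K\in\mathcal L$ with $\hat K\in L^2(\nu)$,
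$$\|K\|^2=c_k\int|\hat K|^2d\nu .$$

**Proof.** We use Harish-Chandra's Plancherel theorem [20]. The group $GL_k(\mathbb H)$ has one conjugacy class of Cartan subgroups. Its Plancherel density is the modulus of the product of the positive roots at the infinitesimal character $(z_1,-\bar z_1,\dots,z_k,-\bar z_k)$. Explicitly, for $\varphi\in C_c(GL_k)$,
$$\int|\varphi|^2dA=c_k\int d\nu\iint\|\hat\varphi\|^2_{HS}\,d\omega\,d\omega',\qquad\hat\varphi=\int e(l)^{-1}\varphi(\omega vl\omega'^{-1})\,\pi_z(l)\,dv\,dl.\tag{A.1}$$
Here half-integer spins $\ell_i$ are also included. By approximation, (A.1) holds for every $\varphi\in L^2$ with $\int e(l)^{-1}|\varphi(\omega vl\omega'^{-1})|\,dv\,dl\,d\omega\,d\omega'<\infty$.

*Test functions.* The function $w$ equals $|g|^{k-1}$ divided by the squares of the proper leading minors, so it is locally bounded below. It is also locally integrable. Indeed, $Q_0^kw$ is finite by (2.4), and the kernel of $Q_0^k$ is locally bounded below wherever $g'-g$ is invertible. Therefore, for $f\in C_c^\infty$, the coefficients
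$$\hat f_m(z,\omega)=\int f(\omega\cdot g)\,w\,\bar\psi_m\,d^*g$$
are bounded. Applying the Laplacian of the diagonal group to $f(\omega\cdot g)$ shows that they decrease rapidly in $z$, uniformly in $\omega$.

The average of $\pi_z(l)_{mm'}$ over the stabilizer of $d$ is $D^{-1}\overline{\psi_m(l\cdot d)}\,\psi_{m'}(d)$. It is zero if some spin is half-integer. Hence
$$\int e(l)^{-1}f(\omega vl\cdot g)\,\pi_z(l)_{mm'}\,dv\,dl=D^{-1}\hat f_m(z,\omega)\,w(g)\psi_{m'}(g).\tag{A.2}$$
For two test functions put
$$K_{ff'}(g,g')=\int f(A\cdot g)\overline{f'(A\cdot g')}\,dA,\qquad\varphi_{ff'}(A)=\int f(A\cdot g)\overline{f'(g)}\,d^*g .$$
Formula (A.2) gives
$$\hat K_{ff'}=D^{-1}\int\sum_m\hat f_m\overline{\hat f'_m}\,d\omega,\qquad(\hat\varphi_{ff'})_{mm'}=D^{-1}\hat f_m(z,\omega)\,\overline{\hat f'_{m'}(z,\omega')} .$$
The same computation with absolute values shows that $K_{ff'}\in\mathcal L$, and that $\varphi_{ff'}$ satisfies the integrability condition after (A.1). Since $|f'|\le Cw$,
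$$\iint|K(g,g')f(g)f'(g')|\,d^*g\,d^*g'\le C_{f,f'}\|K\|_1 .\tag{A.3}$$
Fubini's theorem, justified by (A.3), gives $\langle K_{f_1f_2},K_{f_3f_4}\rangle=\int\varphi_{f_1f_3}\overline{\varphi_{f_2f_4}}\,dA$. In particular these $\varphi$ lie in $L^2$. Now (A.1) yields
$$\langle K,K'\rangle=c_k\int\hat K\,\overline{\hat K'}\,d\nu\tag{A.4}$$
for $K,K'$ in the span $\mathcal L_0$ of the $K_{ff'}$.

*Extension.* A kernel orthogonal to $\mathcal L_0$ annihilates all products $f\otimes f'$, so it is zero. Hence $\mathcal L_0$ is dense in the weighted $L^1$ space $\mathcal L$, and also in $\mathcal L\cap L^2$. By (A.3) and the rapid decay of $\hat K'$, formula (A.4) extends to $K\in\mathcal L$, $K'\in\mathcal L_0$. If $\hat K\in L^2(\nu)$, it gives $|\langle K,K'\rangle|\le C\|K'\|$, so $K\in L^2$. Approximation in $\mathcal L\cap L^2$ completes the proof. ∎

### A.2 Conductance inequality

We prove (1.6) by averaging over a phase, in the spirit of Herman's subharmonicity argument [21]. Put $\Phi_L(\alpha)=\mathbb E\log\det(1+\alpha\,\mathsf t\mathsf t^*)$. We claim that for $0<\epsilon\le1$
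$$\Phi_{2L}(\epsilon^2\alpha^2)\le2(1+2\epsilon)\,\Phi_L(\alpha).\tag{A.5}$$

By Proposition 1, a uniform phase $e^{\mathbf i\phi}$ may be inserted between two blocks of $L$ layers without changing the law. Up to a phase, the total transmission matrix is then
$$\mathsf t=\mathsf t_2(1-\zeta R)^{-1}\mathsf t_1,\qquad\zeta=e^{2i\phi},$$
where $R$ is a product of reflection matrices and $\|R\|<1$. Put
$$W_1=1+\alpha\mathsf t_1^*\mathsf t_1,\quad W_2=1+\alpha\mathsf t_2\mathsf t_2^*,\quad A=\sqrt\alpha\,\big(\mathsf t_2^*W_2^{-1/2},\ \mathsf t_1W_1^{-1/2}\big),\quad Z=A^*(1-\zeta R)^{-1}A .$$
The matrix $Y=\alpha W_2^{-1/2}\mathsf tW_1^{-1/2}$ is a block of $Z$. For $|\zeta|\le1$ we have $Z+Z^*\ge0$. Since $W_1,W_2\ge1$,
$$\frac{\det(1+\epsilon^2\alpha^2\mathsf t\mathsf t^*)}{\det W_1\det W_2}\le\det(1+\epsilon^2Y^*Y)\le\det(1+\epsilon^2Z^*Z)\le|\det(1+\epsilon Z)|^2 .$$
The function $\log|\det(1+\epsilon Z)|$ is harmonic in $|\zeta|\le1$. Its mean over the circle is therefore
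$$\log\det(1+\epsilon A^*A)\le\epsilon\operatorname{tr}A^*A\le\epsilon\log(\det W_1\det W_2),$$
where we used $y/(1+y)\le\log(1+y)$. This proves (A.5).

Take $\alpha_0=16e^3$ and iterate (A.5) with $\epsilon_m=2^{-m}$ and $\alpha_m=\epsilon_m^2\alpha_{m-1}^2$. Then $2^{-m}\log\alpha_m\ge3$ and $\prod_m(1+2\epsilon_m)\le e^2$. With $s_j$ taken for $2^mL$ layers, we obtain
$$2\,\mathbb E\sum_j\big(3-2^{1-m}s_j\big)_+\le2^{-m}\Phi_{2^mL}(\alpha_m)\le e^2\Phi_L(\alpha_0)\le16e^5\,\mathbb E\,\mathsf G_{N,L}.$$
As $m\to\infty$, $2^{-m}s_j\to L\lambda_j$ almost surely. Fatou's lemma gives (1.6).

## References

[1] E. Abrahams, P. W. Anderson, D. C. Licciardello, T. V. Ramakrishnan, Phys. Rev. Lett. 42 (1979) 673.

[2] S. Hikami, A. I. Larkin, Y. Nagaoka, Prog. Theor. Phys. 63 (1980) 707.

[3] F. Evers, A. D. Mirlin, Rev. Mod. Phys. 80 (2008) 1355.

[4] OpenAI, *Pure-point spectrum for the two-dimensional Anderson model at every positive disorder*; *Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three*, preprints (2026), github.com/openai/math.

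[5] F. Germinet, A. Klein, J. Schenker, Ann. Math. 166 (2007) 215.

[6] D. Chicherin, S. Derkachov, A. P. Isaev, *Spinorial R-matrix*, arXiv:1303.4929.

[7] H. Obuse, A. Furusaki, S. Ryu, C. Mudry, arXiv:cond-mat/0702199.

[8] P. Bougerol, J. Lacroix, *Products of Random Matrices with Applications to Schrödinger Operators*, Birkhäuser, 1985.

[9] C. W. J. Beenakker, Rev. Mod. Phys. 69 (1997) 731.

[10] J. Asch, O. Bourget, A. Joye, arXiv:1001.3625.

[11] A. W. W. Ludwig, H. Schulz-Baldes, M. Stolz, arXiv:1212.0322.

[12] A. Grabsch, arXiv:2611.34455.

[13] A. W. Knapp, E. M. Stein, Ann. Math. 93 (1971) 489.

[14] G. Barraquand, I. Corwin, Z. Yang, arXiv:2306.05983.

[15] N. G. de Bruijn, J. Indian Math. Soc. 19 (1955) 133.

[16] I. Schur, J. Reine Angew. Math. 139 (1911) 155.

[17] P. D. Dragnev, E. B. Saff, J. Anal. Math. 72 (1997) 223.

[18] E. B. Saff, V. Totik, *Logarithmic Potentials with External Fields*, Springer, 1997.

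[19] Y. Sakellaridis, A. Venkatesh, Astérisque 396 (2017).

[20] Harish-Chandra, Ann. Math. 104 (1976) 117.

[21] M. R. Herman, Comment. Math. Helv. 58 (1983) 453.
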